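\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\renewcommand{\qedsymbol}{$\boxtimes$}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\Wlo}{W^{\mathrm{lo}}}
\newcommand{\Flo}{F^{\mathrm{lo}}}

\title{Almost sure global solutions for the cubic Schr\"odinger equation on compact manifolds of dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on an arbitrary compact Riemannian manifold of dimension 3. The scaling exponent is $1/2$, and in this generality the deterministic theory requires data in $H^1$. We prove almost sure global well-posedness for Gaussian data of any size and of any regularity $s>\frac12-\delta$, where $\delta>0$ is an absolute constant. No invariant measure and no bilinear estimate is used. The main step is a bound for the metric entropy of the set of solutions of given energy. Together with Gaussian concentration, it allows us to treat the high frequencies of the data as if they were independent of the solution.
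\end{abstract}

Let $M$ be a smooth, compact, connected Riemannian manifold of dimension 3 without boundary. This article is about global solutions of infinite energy for
\begin{equation}\label{NLS}\tag{NLS}
\left\{\begin{aligned}
i\partial_tu+\Delta u&=|u|^2u\quad\text{on }\R\times M,\\
u(0)&=u_0 .
\end{aligned}\right.
\end{equation}
For deterministic data $u_0\in H^s$ there are three regimes.
\begin{itemize}
\item[--] If $s\ge1$, Burq, G\'erard and Tzvetkov \cite{BGT04} proved global existence and uniqueness on every $M$.
\item[--] If $\frac12<s<1$ (subcritical case), what is known depends on the geometry. On $\R^3$, global well-posedness was recently obtained by Su and Zhao \cite{SZ}. On $\mathbb T^3$ and $\mathbb S^3$, bilinear estimates give local well-posedness \cite{B93,BGT05}. On a general manifold the Strichartz estimates lose half a derivative, and they do not reach this range.
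\item[--] If $0<s<\frac12$ (supercritical case), the problem is ill posed already on $\R^3$ \cite{CCT}.
\end{itemize}

Following Bourgain \cite{B96}, Burq and Tzvetkov showed that random data can go past such thresholds. They solved the cubic wave equation with supercritical random data locally on every compact 3-manifold \cite{BT08}, and globally on $\mathbb T^3$ \cite{BT14}. Both results use the derivative gained by the wave propagator, which has no counterpart for \eqref{NLS}.

Our starting point is the work of Poiret \cite{Po} on $\R^3$. He reduces \eqref{NLS} to a confined equation by the lens transform, recovers half a derivative from a bilinear estimate for the harmonic oscillator, and obtains global solutions for supercritical random data. His argument is perturbative and gives positive probability. For randomized radial data on $\R^3$, Camps \cite{Ca} and Shen, Soffer and Wu \cite{SSW} reach probability one by means of dispersion at infinity. In compact geometry there is a local theory on tori, due to Deng, Nahmod and Yue \cite{DNY2}. There is also one on $\mathbb S^2$, due to Burq, Camps, Sun and Tzvetkov \cite{BCST}, who single out globalization as an open problem. Global results in compact geometry usually rest on an invariant measure \cite{B96,DNY1,GLS}, or on a strong nonlinear smoothing effect \cite{CO}.

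We obtain global solutions with probability one, for large supercritical Gaussian data, on every $M$. We know of no earlier global well-posedness result below $H^1$ on a general compact 3-manifold.

The difficulty is the following. The part of the data at frequency $K$ has to be propagated by a linear equation that contains the potential $2|u|^2$. If the potential is independent of that part of the data, the linear solution is still Gaussian. This is the idea of Bringmann \cite{Br} and of Deng, Nahmod and Yue \cite{DNY1}; the unitarity of the linear flow is exploited in \cite{DNY3,BCST}. In these works independence comes from replacing $u$ by the solution with truncated data. For large data and long times we have no useful bound for the error in this replacement. We use two other results instead.
\begin{itemize}
\item[--] An entropy estimate (Section \ref{s:entropy}). At the precision that matters for frequency $K$, there are at most $\exp(EK^{39/20})$ different solutions of energy $E$.
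\item[--] A decoupling result (Section \ref{ss:dec}). With overwhelming probability, for each of the corresponding potentials, the data are within a Cameron--Martin distance $O((EK^{39/20})^{1/2})$ of data that are typical for that potential. The difference has energy $O(EK^{39/20-1-2s})$, which is much less than $E$, and it can be put into the finite energy part of the solution.
\end{itemize}
Section \ref{s:data} decomposes the random data. Sections \ref{s:nonlin} and \ref{s:gauss} contain the deterministic and the Gaussian multilinear estimates. The energy estimate is closed in Section \ref{s:energy}, and the theorems are proved in Section \ref{s:proofs}.

\section{Introduction and notation}

Put $H=-\Delta$ and $\Lambda=(1+H)^{1/2}$. Let $(e_j)$ be a real orthonormal basis of $L^2(M)$ with $\Lambda e_j=\lambda_je_j$. We write
\[
\cL=i\partial_t-H,\qquad G(u)=|u|^2u,\qquad \langle f,f'\rangle=\int_M f\,\overline{f'},\qquad \|f\|_p=\|f\|_{L^p(M)} .
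\]
The letters $K,L,N$ denote dyadic integers. Fix a smooth real function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $P_{\le R}=\chi(\Lambda/R)$ and $P_L=P_{\le L}-P_{\le L/2}$.

\begin{dfn}
The space $\mathcal Y_T$ consists of the functions $u\in C([-T,T];L^2(M))$ for which
\[
\|u\|_{\mathcal Y_T}=\sup_{|t|\le T}\|u(t)\|_6+\Big\|\sup_{6\le p<\infty}p^{-1/2}\|u(t)\|_p\Big\|_{L^2(-T,T)}<\infty .
\]
\end{dfn}

Let $(g_j)$ be independent standard complex Gaussian variables. Given $A>0$, $s\in(0,1]$ and $v_0\in H^1(M)$, we consider the initial data
\begin{equation}\label{data}
u_0^\omega=v_0+A\sum_j\frac{g_j(\omega)}{\lambda_j^{s+3/2}}\,e_j .
\end{equation}

\begin{thm}\label{thm1}
There is an absolute constant $\delta>0$ with the following property. For every $M$, every $s\in(\frac12-\delta,1]$, every $A>0$ and every $v_0\in H^1(M)$, almost surely:
\begin{itemize}
\item[i)] $u_0^\omega$ belongs to $H^\sigma(M)$ for all $\sigma<s$, but not to $H^s(M)$.
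\item[ii)] \eqref{NLS} has a global solution $u$ with data $u_0^\omega$ that belongs to $\mathcal Y_T$ for every $T$. It is the only solution in $\mathcal Y_T$ with these data.
\item[iii)] For every $\sigma<s$ we have $u\in C(\R;H^\sigma(M))$ and $\|u(t)\|_{H^\sigma}\le C_{\omega,\sigma}(1+|t|)^{2/\delta}$.
\end{itemize}
\end{thm}

By \cite[Theorem 3]{BGT04}, smooth data give smooth global solutions. Let $u_N$ be the solution with data $P_{\le N}u_0^\omega$.

\begin{thm}\label{thm2}
Under the same assumptions, for every $T>0$ and $\sigma<s$, the solutions $u_N$ converge to $u$ in probability in $C([-T,T];H^\sigma(M))$.
\end{thm}

\paragraph{Parameters.}
We fix $M,s,A,v_0$ and a small $\delta>0$. The constants in $\lesssim$ may depend on these, but never on $N$, $K$ or $E$. Here $E$ is an energy level, always assumed sufficiently large. We put
\[
T=E^\delta,\qquad K_0=\text{the least dyadic integer}\ge E^{1-8\delta}.
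\]
Most statements concern one frequency $K\ge K_0$. We then write $a\lessapprox b$ if $a\lesssim K^{C\delta}b$ with an absolute constant $C$. Thus
\begin{equation}\label{conv}
E\lessapprox K,\qquad T\lessapprox1,\qquad \log K\lessapprox1,\qquad K^{-s}\lessapprox K^{-1/2}.
\end{equation}
The final estimate gains a power of $K$ that does not depend on $\delta$. We choose $\delta$ so small that the finitely many losses $K^{C\delta}$ are absorbed.

\section{Preliminary results}

In this section we collect the known results that we use.

\subsection{Spectral multipliers and Strichartz estimates}

Let $\varphi$ range over a bounded set of real, smooth, compactly supported functions that are constant on $[0,\frac18]$. By the semiclassical functional calculus \cite[\S2]{BGT04}, the kernel of $\varphi(\Lambda/L)$ satisfies, for every $B$,
\begin{equation}\label{kernel}
|\nabla_x^j\varphi(\Lambda/L)(x,y)|\le C_BL^{3+j}(1+Ld(x,y))^{-B},\qquad j=0,1 .
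\end{equation}
This gives uniform boundedness on all $L^p$, the Bernstein inequalities, and $\sum_{\lambda_j\le L}e_j(x)^2\lesssim L^3$.

\begin{prop}[{\cite[\S2]{BGT04}}]\label{p:BGT}
There is $c>0$ such that, for $|t|\le c/L$ and for intervals $J$ of length at most $c/L$,
\[
\|e^{itH}\varphi(\Lambda/L)\|_{L^1\to L^\infty}\lesssim\min(L^3,|t|^{-3/2}),\qquad
\|e^{-itH}\varphi(\Lambda/L)f\|_{L^2(J;L^6)}\lesssim\|f\|_2 .
\]
\end{prop}

On such an interval, Duhamel's formula bounds $\|P_Lv\|_{L^2(J;L^6)}$ by $\min_J\|P_Lv\|_2+\|P_L\cL v\|_{L^1(J;L^2)}$. We square, and sum over $J$ and $L$. For $0<T'\le T$ this gives
\begin{equation}\label{strich}
\sum_LL\|P_Lv\|^2_{L^2(0,T';L^6)}\lesssim T\|v\|^2_{L^\infty(0,T';H^1)}+T\|\cL v\|^2_{L^\infty(0,T';L^2)} .
\end{equation}

\subsection{Gaussian vectors}

We use Fernique's theorem, the Gaussian Poincar\'e inequality, and the equivalence of the moments of Gaussian polynomials of bounded degree \cite{Bog}. We also use concentration of measure in the following form \cite{Ma}. If $g$ is a standard complex Gaussian vector in a finite-dimensional Hilbert space and $\mathcal G$ is a Borel set, then
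\begin{equation}\label{conc}
\PP\big(\operatorname{dist}(g,\mathcal G)\ge r\big)\le\frac{e^{-r^2/4}}{\PP(g\in\mathcal G)} .
\end{equation}

\subsection{Covering numbers}

\begin{dfn}
A subset of a normed space is \emph{$(n,\varepsilon)$-small} if it is a union of at most $e^{n'}$ sets of diameter at most $\varepsilon'$, where $n'\lessapprox n$ and $\varepsilon'\lessapprox\varepsilon$. A linear operator is $(n,\varepsilon)$-small if the image of the unit ball is.
\end{dfn}

A sum of $O(\log^2K)$ sets that are $(n,\varepsilon)$-small is $(n,\varepsilon)$-small. The composition of an $(n,\varepsilon_1)$-small operator and an $(n,\varepsilon_2)$-small operator is $(n,\varepsilon_1\varepsilon_2)$-small.

\begin{prop}[Artstein, Milman and Szarek \cite{AMS}]\label{p:AMS}
There are absolute constants $a,b$ with the following property. Let $S$ be an operator from a Banach space to a Hilbert space. If the image of the unit ball under $S$ is covered by $e^n$ balls of radius $\varepsilon$, then the image of the unit ball under $S^*$ is covered by $e^{bn}$ balls of radius $a\varepsilon$.
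\end{prop}

Let $I=[0,T']$ with $T'\le T$. For a dyadic number $h\le1$, let $\mathcal I_h$ be the partition of $I$ by the intervals $[jh,(j+1)h)$. The next lemma is a form of Maurey's empirical method \cite{Pi}.

\begin{lem}\label{l:maurey}
Let $K^{-50}\le h\le1$, $1\le n\le K^4$ and $B\ge1$. Let $\mathcal X$ be a Hilbert space or $L^2(\R;L^{1/\delta}(M))$. Let $\phi:I\times M\to\mathcal X$ satisfy $\|\phi\|\le B$, and assume that on each $J\times M$, $J\in\mathcal I_h$, it is $\frac12$-H\"older with constant $K^C$. Then the operator
\[
L^2(I;L^1)\to\ell^2(\mathcal I_h;\mathcal X),\qquad f\mapsto\Big(\int_{J\times M}f\phi\Big)_{J}
\]
is $(n,Bn^{-1/2})$-small.
\end{lem}

\begin{proof}
Let $f$ be in the unit ball and put $a_J=\|f\|_{L^1(J\times M)}$, so that $\sum a_J^2\le h$. If $nh<1$, the norm of the operator is at most $Bn^{-1/2}$ and we are done.

Otherwise, round $\max(a_J,h)$ up to a power of two and call the result $a_J$ again. We still have $\sum a_J^2\lessapprox h$. The vector $a_J^{-1}\int_{J\times M}f\phi$ is the mean of a random vector of the form $\zeta\phi(t,x)$ with $|\zeta|\le1$. The space $\mathcal X$ has type 2. Hence some average of $k=\lceil nh\rceil$ such vectors lies within $O(Bk^{-1/2})$ of the mean. This remains true when each $(\zeta,t,x)$ is moved to a fixed grid with $K^{C}$ points. The logarithm of the number of approximants is $\lesssim(T/h)k\log K\lessapprox n$. The square of the total error is $\lesssim\sum a_J^2B^2/k\lessapprox B^2/n$.
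\end{proof}

\section{The entropy estimate}\label{s:entropy}

In this section we count the approximate solutions of energy $E$. Fix $K\ge K_0$ and set
\[
n=EK^{19/10},\qquad\mathcal N_K=EK^{39/20},\qquad\varepsilon_K=E^{1/4}K^{-1/2-1/48}.
\]
For $I=[0,T']$ we write $X=L^2(I;L^4)$ and $X'=L^2(I;L^{4/3})$. We are given two functions $\Wlo,\Flo$ on $[0,T]\times M$ with
\begin{equation}\label{lo1}
\|\Wlo(t)\|_\infty\le1,\qquad\|\Flo(t)\|_2\le E^{1/2}.
\end{equation}

\begin{dfn}
A path $v\in C([0,T'];H^1)$, $0<T'\le T$, is \emph{admissible} if
\begin{gather}
\|v(t)\|_{H^1}^2+\|v(t)\|_4^4\le10E,\label{A1}\\
\cL v=G(v+\Wlo)-\Flo+\rho\quad\text{with}\quad\|\rho(t)\|_2\le K^{-1/2+2\delta}E^{1/2}.\label{A2}
\end{gather}
It is \emph{compatible} with a function $u$ if moreover $w=u-\Wlo-v$ satisfies $\|w(t)\|_\infty\le K^{-1/2+2\delta}$ and $\mathbf 1_{\Lambda<K/4}\,w(t)=0$ on $[0,T']$.
\end{dfn}

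\begin{thm}\label{t:entropy}
There is a nonempty set $\mathcal A=\mathcal A(K,\Wlo,\Flo)$ of at most $e^{\mathcal N_K}$ piecewise continuous paths $[0,T]\to H^1$, all satisfying \eqref{A1}, with the following property. For every function $u$ there is $v^*\in\mathcal A$ such that every admissible path $v$ compatible with $u$, on any interval $[0,T']$, satisfies
\[
\|v-v^*\|_{L^2(0,T';L^4)}\lessapprox\varepsilon_K .
\]
\end{thm}

We prove it by showing that the Duhamel operator is a strong contraction once a set of small entropy is factored out. Arguments of this kind are classical for dissipative equations, see for instance \cite{CE}.

\subsection{Entropy of the Strichartz operator}

Let $\widetilde P_L=P_{\le2L}-P_{\le L/4}$, so that $\widetilde P_LP_L=P_L$. For dyadic $\tau\le1$ define
\[
S_{L,\tau}:X'\to\ell^2(\mathcal I_\tau;L^2),\qquad S_{L,\tau}f=\Big(\int_Je^{itH}\widetilde P_Lf(t)\,dt\Big)_J .
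\]
Its adjoint maps $(\phi_J)$ to $\sum_J\mathbf 1_J(t)e^{-itH}\widetilde P_L\phi_J\in X$. By Bernstein's inequality, $\|S_{L,\tau}\|^2\lesssim\tau L^{3/2}$.

\begin{prop}\label{p:S}
Let $L\le K^{10}$, $\tau\ge K^{-50}$ and $L^2\tau\le K$. Then $S_{L,\tau}$ and $S_{L,\tau}^*$ are $(n,E^{-1/4}K^{-1/48})$-small.
\end{prop}

\begin{proof}
By Proposition \ref{p:AMS} it is enough to consider $S=S_{L,\tau}$. For $f$ in the unit ball of $X'$ and $\mu>0$, write $f=f_{\le\mu}+f_{>\mu}$, where $f_{\le\mu}$ is the restriction of $f$ to the set $|f(t,x)|\le\mu^3\|f(t)\|_{4/3}$. Then
\begin{equation}\label{split}
\|f_{\le\mu}\|_{L^2L^2}\le\mu,\qquad\|f_{>\mu}\|_{L^2L^1}\le\mu^{-1}.
\end{equation}

\emph{First bound.} We have $\|Sf_{\le\mu}\|\lesssim\tau^{1/2}\mu$. To $f_{>\mu}$ we apply Lemma \ref{l:maurey} with $\phi(t,y)=e^{itH}\widetilde P_L\delta_y\in L^2$, where $\delta_y$ is the Dirac mass, and $B\sim L^{3/2}$. It shows that the vectors $Sf_{>\mu}$ form an $(n,\mu^{-1}L^{3/2}n^{-1/2})$-small set. We optimize in $\mu$ and find that $S$ is $(n,\varepsilon)$-small with
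\begin{equation}\label{first}
\varepsilon^2=(L^3\tau/n)^{1/2}.
\end{equation}

\emph{Second bound.} Assume first that $\tau\le c/L$. The kernel of $S^*S$ is
\[
\sum_{J\in\mathcal I_\tau}\mathbf 1_J(t)\mathbf 1_J(t')\,e^{-i(t-t')H}\widetilde P_L^2 .
\]
For dyadic $h\le\tau$, let $\mathcal K_h$ be the part with $h\le|t-t'|<2h$. The parts with $h<K^{-50}$ have total norm $\lesssim K^{-50}L^{3/2}\le K^{-35}$ from $X'$ to $X$, which is negligible.

Let $h\ge K^{-50}$. On $L^2L^2$ the norm of $\mathcal K_h$ is $\lesssim h$. By Proposition \ref{p:BGT}, $\mathcal K_h$ maps a Dirac mass in space-time to a function of norm $\lesssim h^{-1}$ in $L^2L^\infty$. Sources in different intervals of $\mathcal I_h$ give outputs whose time supports have bounded overlap. Lemma \ref{l:maurey}, followed by Bernstein's inequality from $L^{1/\delta}$ to $L^\infty$, therefore shows that $\mathcal K_h:L^2L^1\to L^2L^\infty$ is $(n,h^{-1}n^{-1/2})$-small.

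For each such $h$ and each dyadic $1\le\theta\le K^{100}$, put $\mu=(\theta h)^{-1}n^{-1/4}$ and record the piece of the covering that contains $\mathcal K_h(\mu f_{>\mu})$. This divides the unit ball of $X'$ into $e^{n'}$ classes, with $n'\lessapprox n$. If $f$ is the difference of two elements of one class, then for all these $h$ and $\theta$,
\[
\mathcal K_hf=f'+f'',\qquad\|f'\|_{L^2L^2}\lesssim\theta^{-1}n^{-1/4},\qquad\|f''\|_{L^2L^\infty}\lessapprox\theta n^{-1/4}.
\]
By \eqref{split} and the compactness of $M$, we can also write $f=\sum_{\theta\ge1}f_\theta$ with $\|f_\theta\|_{L^2L^2}\lesssim\theta$ and $\|f_\theta\|_{L^2L^1}\lesssim\theta^{-1}$. The pairing of $\mathcal K_hf$ with $f_\theta$ is thus $\lessapprox n^{-1/4}$ for $\theta\le K^{100}$. Larger $\theta$ are negligible, because $\|\mathcal K_hf\|_{L^2L^\infty}\lesssim K^{30}$. Summing over $h$ and $\theta$ gives $\|Sf\|^2\lessapprox n^{-1/4}$.

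If $\tau>c/L$, choose a dyadic $\tau_0\in(c/(2L),c/L]$. Then $S_{L,\tau}$ is $S_{L,\tau_0}$ followed by a summation map of norm at most $(\tau/\tau_0)^{1/2}$. In all cases, $S$ is $(n,\varepsilon)$-small with
\begin{equation}\label{second}
\varepsilon^2=(1+L\tau)\,n^{-1/4}.
\end{equation}

\emph{Conclusion.} The minimum of \eqref{first} and \eqref{second} is at most
\[
n^{-1/4}+(L^3\tau/n)^{1/3}(L\tau n^{-1/4})^{1/3}\le n^{-1/4}+K^{2/3}n^{-5/12}
=E^{-1/2}\big(E^{1/4}K^{-19/40}+E^{1/12}K^{-1/8}\big).
\]
Since $E\lessapprox K$, this is $\lessapprox E^{-1/2}K^{-1/24}$.
\end{proof}

\subsection{Entropy for the linear equation}

\begin{prop}\label{p:lin}
For $r>0$, let $\mathcal B(r)$ be the set of $y\in C(I;H^1)$ with $\sup_I\|y\|_{H^1}^2\le40E$ and $\|\cL y\|_{X'}\le E^{1/2}r$. Then $\mathcal B(r)$ is $(n,K^{-1/24}r+\varepsilon_K)$-small in $X$.
\end{prop}

\begin{proof}
As $\|P_Ly\|_4\lesssim L^{-1/4}E^{1/2}$, the frequencies $L>K^{10}$ contribute less than $\varepsilon_K$. For $L\le K^{10}$ put $\tau_L=\min(1,K/L^2)$. On an interval $J\in\mathcal I_{\tau_L}$ with left endpoint $t_J$,
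\[
P_Ly(t)=e^{-i(t-t_J)H}P_Ly(t_J)-i\int_{t_J}^te^{-i(t-t')H}P_L\cL y(t')\,dt' .
\]

Consider the first term. If $L^2\le K$, the family $(P_Ly(t_J))_J$ lies in a ball of radius $K$ in a space of dimension $\lessapprox K^{3/2}$, so it can be covered to precision $K^{-10}$ with entropy $\lessapprox n$. If $L^2>K$, then $\sum_J\|P_Ly(t_J)\|_2^2\lessapprox E/K$, and we apply Proposition \ref{p:S} to $S^*_{L,\tau_L}$. In both cases the first terms form an $(n,\varepsilon_K)$-small set.

For the second term, decompose the region $t'<t$ into products of the left half and the right half of dyadic subintervals of $J$. The integral becomes
\[
\sum_{\tau<\tau_L}S_{L,\tau}^*\,\Theta_\tau\,S_{L,\tau}\,P_L\cL y ,
\]
where $\Theta_\tau$ is a partial shift of $\ell^2(\mathcal I_\tau;L^2)$, of norm at most 1. For $\tau\ge K^{-50}$, the operator $S_{L,\tau}^*\Theta_\tau S_{L,\tau}$ is $(n,E^{-1/2}K^{-1/24})$-small by Proposition \ref{p:S}. The other $\tau$ contribute a norm $\lesssim K^{-35}$. It remains to sum over $\tau$ and $L$.
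\end{proof}

\subsection{Proof of Theorem \ref{t:entropy}}

Fix $T'$, and let $v,v'$ be admissible on $[0,T']$. By \eqref{A1}, \eqref{A2} and H\"older's inequality,
\[
\|\cL(v-v')\|_{X'}\lessapprox E^{1/2}\big(\|v-v'\|_X+K^{-1/2}\big).
\]
By Proposition \ref{p:lin}, a set of admissible paths of diameter $r$ in $X$ is therefore $(n,K^{-1/24}r+\varepsilon_K)$-small. The set of all admissible paths has diameter $\lessapprox E^{1/4}$. After 13 subdivisions we find that it is $(n,\varepsilon_K)$-small.

For each $T'\in K^{-10}\mathbb N$ with $T'\le T$, choose one path in each piece and extend it by zero. Let $\mathcal A$ consist of these paths and of $0$. Then $\log|\mathcal A|\lessapprox n$, so $|\mathcal A|\le e^{\mathcal N_K}$. Rounding $T'$ down costs $O(K^{-5}E^{1/4})$ in $X$. Hence every admissible path, on any interval, is at distance $\lessapprox\varepsilon_K$ from an element of $\mathcal A$.

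Next let $v,v'$ be admissible and compatible with the same $u$. On their common interval, $\|v-v'\|_X\lessapprox K^{-1/2}$. We also have $\|\cL v\|_2\lesssim E^{3/2}$. So \eqref{strich} and interpolation with $\|P_Lv\|_2\lesssim L^{-1}E^{1/2}$ give $\|P_Lv\|_X\lessapprox L^{-5/8}E^{3/2}$, and the same holds for $v'$. Since $v-v'$ has no frequency below $K/4$,
\[
\|v-v'\|_X\lessapprox\min(K^{-1/2},K^{-5/8}E^{3/2})\le K^{-1/2}(K^{-1/8}E^{3/2})^{1/6}=\varepsilon_K .
\]

Finally fix $u$. If no admissible path is compatible with it, any $v^*$ will do. Otherwise take compatible admissible paths $v_j$ whose lengths tend to the supremum of the possible lengths. Infinitely many of them are close to the same $v^*\in\mathcal A$. We compare any compatible admissible $v$ with these $v_j$ and let $j\to\infty$. \hfill$\boxtimes$

\section{Random initial data and Sobolev spaces}\label{s:data}

In this section we check the regularity of the data and write them in terms of white noises.

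By Weyl's law, $\lambda_j^3\sim j$. Hence $\EE\|u_0^\omega\|^2_{H^\sigma}<\infty$ for $\sigma<s$, while $\sum\lambda_j^{-3}|g_j|^2=\infty$ almost surely. This proves part i) of Theorem \ref{thm1}.

Let $\Pi_K=\mathbf 1_{\Lambda\le2K}$. Choose a real $\psi\in C_c^\infty((\frac12,2))$ with $\sum_K\psi(\lambda/K)^2=1$ for $\lambda\ge1$. We fix $N$ and set
\[
m_K=AK^{3/2}\Lambda^{-s-3/2}\psi(\Lambda/K)P_{\le N},\qquad\ell_K=Hm_K .
\]
The multipliers $K^sm_K$ and $K^{s-2}\ell_K$ satisfy \eqref{kernel} uniformly in $N$, and they vanish for $K>2N$. Let $\gamma_K$ be independent standard complex Gaussian vectors in the spaces $\Pi_KL^2$, and put
\[
\xi_K^0=K^{-3/2}\gamma_K .
\]
A comparison of covariances shows that $P_{\le N}u_0^\omega$ has the same law as
\begin{equation}\label{model}
P_{\le N}v_0+\sum_Km_K\xi_K^0 .
\end{equation}
Until the end of Section \ref{s:energy} we work with the data \eqref{model}.

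The law of $\xi_K^0$ is invariant under complex conjugation and under all unitary maps of $\Pi_KL^2$. Moreover $\EE|\xi_K^0(x)|^2\lesssim1$. By Bernstein's inequality from $L^{1/\delta}$, the moments of order at most 8 of $\|\xi_L^0\|_\infty$ are $\lessapprox1$ for $L\le K^2$.

Given any family $\xi=(\xi_L)_{K_0\le L\le2N}$ with $\xi_L\in\Pi_LL^2$, and a frequency $K$ in the same range, we use the notation
\begin{equation}\label{notation}
W_L=m_L\xi_L,\qquad\Wlo=\sum_{L\le K/4}W_L,\qquad w=\sum_{L\ge K/2}W_L,\qquad\eta=\ell_K\xi_K .
\end{equation}
All such sums are restricted to $K_0\le L\le2N$. When $K$ is fixed we write $m,\ell,\Pi,P$ for $m_K,\ell_K,\Pi_K,P_{\le K}$.

\section{The nonlinear estimates}\label{s:nonlin}

In this section we study $\ell G(z)$ for $z=v+\Wlo$. We remove the term $2|z|^2\ell z$, which will be carried by the linear flow, and we treat the term $z^2\overline{\ell z}$ by a normal form in the sense of Shatah \cite{Sh}.

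\subsection{A trilinear form}

Write $[p]=p(y)-p(x)$. Let $|p|_r$ be the norm of $(1+Kd(x,y))^{-1}[p]$ in $L^r(M\times M)$, for the measure $K^3(1+Kd(x,y))^{-10}dx\,dy$. Both marginals of this measure have bounded density. Therefore
\begin{equation}\label{semi}
|p|_r\lesssim\|p\|_r,\qquad|p|_2\lesssim K^{-1}\|\nabla p\|_2,\qquad|p|_\infty\lesssim K^{-1}\|\nabla p\|_\infty .
\end{equation}
For the second inequality we used $|[p]|\lesssim d(x,y)(\mathcal M|\nabla p|(x)+\mathcal M|\nabla p|(y))$, where $\mathcal M$ is the maximal function. The operators $1-P$, $\nabla P$, $\nabla m$ and $\ell$ vanish on constants, so they are integrals of $[p]$ against kernels controlled by \eqref{kernel}. Hence
\begin{equation}\label{highpass}
\|p-Pp\|_r+K^{-1}\|\nabla Pp\|_r+K^{-1/2}\|\nabla mp\|_r+K^{-3/2}\|\ell p\|_r\lessapprox|p|_r .
\end{equation}

We define a real-trilinear operator by
\begin{align*}
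\cT(\phi,p,q)(x)={}&\int_M\ell(x,y)\Big((\phi(x)+\phi(y))\,[p]\,\overline{[q]}+\overline{\phi(x)}\,[p]\,[q]\Big)dy\\
&+(\phi+P\phi)(p-Pp)\,\overline{\ell q}+\overline{m\phi}\;\nabla Pp\cdot\nabla Pq+2P\phi\;\nabla Pp\cdot\nabla\overline{mq},
\end{align*}
where the dot is complex bilinear. By \eqref{kernel}, \eqref{highpass} and H\"older's inequality,
\begin{equation}\label{T}
\|\cT(\phi,p,q)\|_r\lessapprox K^{3/2}\|\phi\|_{r_0}|p|_{r_1}|q|_{r_2},\qquad\frac1r=\frac1{r_0}+\frac1{r_1}+\frac1{r_2}\le1 .
\end{equation}

\subsection{The normal form}

In the rest of the section we assume that
\begin{equation}\label{lo2}
\|\Wlo\|_\infty\le1,\qquad|\Wlo|_\infty\lessapprox K^{-1/2},\qquad\ell\Wlo=0 .
\end{equation}
For $v\in H^1$ put $z=v+\Wlo$, $a=Pz$ and $b=\overline{mz}$, and define
\begin{align*}
\Gamma(v)&=a^2b,\\
\Phi(v)&=\cT(z,v,v)+\cT(z,\Wlo,\Wlo)+ab\,PG(z)-\tfrac12a^2\,\overline{mG(z)}-|z|^2\,\Pi\Gamma(v),\\
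\Psi(v)&=\cT(z,\Wlo,v)+\cT(z,v,\Wlo).
\end{align*}
If $v$ satisfies \eqref{A1}, the Sobolev and Bernstein inequalities give
\begin{equation}\label{norms}
\|z\|_4\lesssim E^{1/4},\qquad\|z\|_6\lesssim E^{1/2},\qquad\|a\|_8+K^{1/2}\|b\|_8\lessapprox K^{1/8}E^{1/2}.
\end{equation}
Using \eqref{T} and $E\lessapprox K$, we deduce that $\|\Phi(v)\|_1\le K^C$ and
\begin{equation}\label{sizes}
\|\Gamma(v)\|_1\lessapprox K^{-1/2}E,\qquad\|\ell v\|_2+\|\Gamma(v)\|_2\lessapprox K^{1/2}E^{1/2},\qquad\|\Psi(v)\|_2\lessapprox KE^{1/2}.
\end{equation}

\begin{prop}\label{p:lip}
If $v$ and $v^*$ satisfy \eqref{A1}, then $\|\Phi(v)-\Phi(v^*)\|_1\lessapprox K^{1/2}E^{3/4}\|v-v^*\|_4$.
\end{prop}

\begin{proof}
We change one factor at a time and put $v-v^*$ in $L^4$.

In $\cT(z,v,v)$, at least one of the last two slots contains $v$ or $v^*$. We estimate it by $|v|_2+|v^*|_2\lesssim E^{1/2}/K$ and put the remaining factor in $L^4$. By \eqref{T} this gives the constant $K^{1/2}E^{3/4}$. For $\cT(z,\Wlo,\Wlo)$ the constant is $K^{1/2}$, by \eqref{lo2}.

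In the last three terms, the difference may fall on a factor outside $G(z)$ and $\Gamma(v)$. We then use $\|G(z)\|_2+K^{1/2}\|\Gamma(v)\|_2\lessapprox E^{3/2}$ and obtain the constant $K^{-1/2}E^{7/4}$. Otherwise, with $z^*=v^*+\Wlo$, we use \eqref{norms} and
\[
\|G(z)-G(z^*)\|_{4/3}\lesssim E^{1/2}\|v-v^*\|_4,\qquad\|\Gamma(v)-\Gamma(v^*)\|_2\lessapprox K^{-1/4}E\|v-v^*\|_4 ,
\]
and we obtain $K^{-1/4}E^{3/2}$. Both constants are $\lessapprox K^{1/2}E^{3/4}$, since $E\lessapprox K$.
\end{proof}

\begin{prop}\label{p:nf}
Assume that $\cL\Wlo=\Flo$, that $v$ is admissible, and that $v^*$ satisfies \eqref{A1}. Put $V=2|v^*+\Wlo|^2$. Then
\begin{equation}\label{nf}
\ell G(z)-V\ell v=\Phi(v)+\Psi(v)+\mathcal R-\tfrac12(\cL-V\Pi)\Gamma(v),
\end{equation}
where $\|\mathcal R\|_1\lessapprox K^{1/2}E^{3/4}\|v-v^*\|_4+E/K$.
\end{prop}

\begin{proof}
Expand $G(z(y))$ around $z(x)$ and integrate against the real kernel $\ell(x,y)$, whose integral in $y$ is zero. We find that $\ell G(z)-2|z|^2\ell z-z^2\overline{\ell z}$ is the first term of $\cT(z,z,z)$. The second term of $\cT(z,z,z)$ is $(z^2-a^2)\overline{\ell z}$.

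We have $\cL b=-2\overline{\ell z}-\overline{m\cL z}$. By the product rule,
\[
\tfrac12\cL\Gamma=-a^2\,\overline{\ell z}+b\,\nabla a\cdot\nabla a+2a\,\nabla a\cdot\nabla b+ab\,P\cL z-\tfrac12a^2\,\overline{m\cL z}.
\]
The second and third terms here are the last two terms of $\cT(z,z,z)$. Since $\cL z=G(z)+\rho$ and $\ell z=\ell v$, we obtain \eqref{nf} with
\[
\mathcal R=(2|z|^2-V)\big(\ell v+\tfrac12\Pi\Gamma\big)+ab\,P\rho-\tfrac12a^2\,\overline{m\rho}.
\]
The bound follows from $\|2|z|^2-V\|_2\lesssim E^{1/4}\|v-v^*\|_4$, \eqref{sizes}, \eqref{norms} and \eqref{A2}.
\end{proof}

\section{Estimates for the Gaussian terms}\label{s:gauss}

In this section there is no time evolution. We introduce a few functions of the family $\xi$ and bound their expectations at $\xi=\xi^0$. We use the notation \eqref{notation}, and also
\begin{gather*}
R=K^{1/120},\qquad w'=\sum_{K/2\le L\le KR}W_L,\qquad w''=w-w',\\
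W'=\sum_{K/R\le L\le K/4}W_L,\qquad W^\sharp=(1-P_{\le R})\Wlo .
\end{gather*}
We write $f^+=f$ and $f^-=\bar f$.

\subsection{Averaging in space}

Put $\|Z\|_*=\|\Lambda^{-1}Z\|_4+K^{1/2}|\int_MZ|$. By duality with $W^{1,4/3}$,
\begin{equation}\label{dual}
\Big|\int Zq^\pm\Big|\lesssim\|Z\|_*\|q\|_{H^1},\qquad\Big|\int Zq^\pm q^\pm\Big|\lesssim\|Z\|_*\|q\|_4\|q\|_{H^1}
\end{equation}
for all choices of signs.

\begin{prop}\label{p:space}
Let $\varpi$ be one of $1$, $(\Wlo)^\pm$, $(\Wlo)^\pm(\Wlo)^\pm$ and $(W^\sharp)^\pm$.
\begin{itemize}
\item[i)] Let $Z$ be $\varpi\Im(\eta\bar y)$ or $\varpi\eta y$, with $y\in\{w',w''\}$. Then $\EE\|Z\|_*\lessapprox1$. If $y=w''$ or $\varpi=(W^\sharp)^\pm$, then $\EE\|Z\|_*\lessapprox R^{-1/2}$.
\item[ii)] Let $Z$ be $\varpi\eta|w|^2$, $\varpi\eta\bar w^2$ or $\Im(\eta\bar w)|w|^2$. Then $\EE\|Z\|_*\lessapprox K^{-1/2}$.
\end{itemize}
\end{prop}

\begin{proof}
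Let $B/K$ denote the asserted bound. At each point, the standard deviations of $\eta$, $w$, $w'$, $w''$, $\Wlo$ and $W^\sharp$ are $\lessapprox K^{3/2}$, $K^{-1/2}$, $K^{-1/2}$, $(KR)^{-1/2}$, $1$ and $R^{-1/2}$ respectively. Hence $\EE|Z(x)|^2\lessapprox B^2$.

Condition on the $\gamma_L$ with $L\le K/4$; this fixes $\varpi$. The conditional mean of $Z$ is zero. This follows from complex conjugation for the terms containing $\Im$, and from rotation of the phase for the others. We apply the Poincar\'e inequality in the variables $\gamma_L$, $L\ge K/2$. The maps $\gamma_K\mapsto\eta$ and $\gamma_L\mapsto W_L$ have norms $\lesssim K^{1/2-s}$ and $\lesssim L^{-3/2-s}$ on $L^2$. We obtain
\[
\EE|\langle Z,f\rangle|^2\lessapprox B^2K^{-3}\|f\|_2^2 .
\]
The choice $f=1$ bounds $\int Z$. Next take for $f$ the kernel of $\Lambda^{-1}P_L$ at $x$, for which $\|f\|_2\lesssim L^{1/2}$ and $\|f\|_1\lesssim L^{-1}$. This gives
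\[
\|\Lambda^{-1}Z(x)\|_{L^2(\Omega)}\lessapprox B\sum_L\min(K^{-3/2}L^{1/2},L^{-1})\lesssim B/K .
\]
The same bound holds in $L^4(\Omega)$, and we integrate in $x$.
\end{proof}

\subsection{Averaging in time}

The terms of Proposition \ref{p:space} i) do not decay with $K$, and neither does the contribution of $\Psi$. For them we shall use the oscillation of the free flow. Define the real-bilinear forms
\begin{align*}
\alpha(\phi,q)&=\Im\langle\xi_K,\cT(\phi,W',q)+\cT(\phi,q,W')\rangle,\\
\beta^y(\phi,q)&=\int_M2\Im(\eta\bar y)\Re(\phi\bar q)+\Im(\eta y\bar\phi\bar q).
\end{align*}
The form $\beta^y$ is symmetric. Let $\phi$ be $e_j$ or $ie_j$ with $\lambda_j\le2R$, so that $\|\phi\|_\infty\lesssim R^{3/2}$. Each of $\alpha(\phi,\cdot)$ and $\beta^{w'}(\phi,\cdot)$ can be written as $\Re\langle Y(\xi),\cdot\rangle$. Let $\mathfrak Y$ be the collection of these $O(R^3)$ fields $Y$.

Each $Y\in\mathfrak Y$ is a sum of $O(\log K)$ terms of the form
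\begin{equation}\label{elem}
O_0\big(pp'-\EE(pp')\big),\qquad p=O_1\xi_K^\pm,\quad p'=O_2W_L^\pm,\quad K/R\le L\le KR .
\end{equation}
Here the $O_i$ are deterministic linear operators, of norm at most $o_i$ on every $L^r$, and $o_0o_1o_2\lessapprox K^{3/2}R^{3/2}$. To see this, expand the differences $[\,\cdot\,]$ in $\cT$, write $\nabla f\cdot\nabla f'=\sum_iX_if\,X_if'$ with finitely many smooth real vector fields, and transpose the operators acting on $q$. The subtraction of the means changes nothing. In $\alpha$ they vanish by independence, and in $\beta^{w'}$ they add up to zero because $\EE\Im(\eta\overline{w'})=\EE(\eta w')=0$.

With $\tau=K^{-3/2}$, define
\[
\widetilde Y(\xi)=\frac1\tau\int_0^\tau e^{ihH}Y(e^{-ihH}\xi)\,dh .
\]

\begin{prop}\label{p:time}
We have $\EE\sum_{Y\in\mathfrak Y}\|\widetilde Y\|_{H^{-1}}\lessapprox R^7K^{-1/16}$.
\end{prop}

\begin{proof}
It suffices to prove $\EE\|\widetilde Y\|_{H^{-1}}^2\lessapprox R^7K^{-1/8}$ for one term \eqref{elem}. Put $B=KR^2$, so that $o_0o_1o_2L^{-s}\lessapprox B$. H\"older's inequality and the Poincar\'e inequality give
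\begin{equation}\label{Y1}
\EE\|Y\|_2^2\lessapprox B^2,\qquad\EE|\langle Y,f\rangle|^2\lessapprox B^2(K/R)^{-3}\|f\|_2^2 .
\end{equation}
Since $e^{-ihH}\xi^0$ has the same law as $\xi^0$, the field $\widetilde Y$ satisfies the same bounds.

Let $\Pi'=\mathbf 1_{\Lambda\le K^{13/12}}$ and $h,h'\in[0,\tau]$. We claim that
\begin{equation}\label{Y2}
\big|\EE\langle\Pi'e^{ihH}Y(e^{-ihH}\xi),\,e^{ih'H}Y(e^{-ih'H}\xi)\rangle\big|\lessapprox B^2K^{1/8}\min\big(1,(L^2|h-h'|)^{-3/2}\big).
\end{equation}
By Wick's formula, the expectation is a sum of two integrals over $M\times M$ of a product of three kernels. In the first integral these are the kernels of
\[
O_0^*\Pi'e^{i(h-h')H}O_0,\qquad K^{-3}O_1\Pi e^{\mp i(h-h')H}O_1^*,\qquad L^{-3}O_2m_L^2e^{\mp i(h-h')H}O_2^* .
\]
The first two have Hilbert--Schmidt norms $\lesssim o_0^2K^{13/8}$ and $\lesssim o_1^2K^{-3/2}$. As $\tau\le c/L$, Proposition \ref{p:BGT} bounds the third pointwise by a constant times $o_2^2L^{-2s}\min(1,(L^2|h-h'|)^{-3/2})$. The second integral vanishes unless $L=K$. In that case each of its two covariance kernels contains one factor $m_K$, and the same estimates apply. This proves \eqref{Y2}.

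Averaging \eqref{Y2} in $h$ and $h'$ gives $\EE\|\Pi'\widetilde Y\|_2^2\lessapprox B^2R^2K^{-3/8}$. We use this for the frequencies between $K^{7/8}$ and $K^{13/12}$. For the lower frequencies we use the second bound in \eqref{Y1} with $f=e_j$, and for the higher ones the first. The result is
\[
\EE\|\widetilde Y\|^2_{H^{-1}}\lessapprox B^2\big(R^3K^{-3}K^{7/8}+R^2K^{-3/8}K^{-7/4}+K^{-13/6}\big)\lesssim R^7K^{-1/8}. \qedhere
\]
\end{proof}

\begin{dfn}
Let $\mathcal F_K$ be the following list of nonnegative functions of $\xi$: the norms $\|Z\|_*$ of Proposition \ref{p:space}, and $\sum_{Y\in\mathfrak Y}\|\widetilde Y\|_{H^{-1}}$. Functions that vanish identically are left out. The length of the list is bounded by an absolute constant.
\end{dfn}

\section{The energy estimate}\label{s:energy}

In this section we prove a bound for $u_N$ that is uniform in $N$.

\begin{thm}\label{t:apriori}
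Let $\sigma<s$. For all large $E$ and all $N$, with $T=E^\delta$,
\[
\PP\Big(\|u_N\|_{\mathcal Y_T}+\sup_{|t|\le T}\|u_N(t)\|_{H^\sigma}>E^2\Big)\le\exp(-E^\delta).
\]
\end{thm}

We write $u$ for the solution with data \eqref{model}, and we consider positive times. Negative times follow by complex conjugation.

\subsection{Decoupling}\label{ss:dec}

We construct paths $\xi_K(t)\in\Pi_KL^2$ on $[0,T]$, by induction on $K=K_0,\dots,2N$. They solve
\begin{equation}\label{linear}
\cL\xi_K=\Pi_K(V_K\xi_K),\qquad V_K=2|v_K^*+\Wlo|^2 .
\end{equation}
Here $\Wlo$ is formed from the earlier paths by \eqref{notation}, $\Flo=\cL\Wlo$, and $v_K^*\in\mathcal A(K,\Wlo,\Flo)$. The flow $U_K(t)$ of \eqref{linear} is unitary. We set
\[
\Sigma_K(t)=\sup\Big\{\Big|\int_0^t\langle\zeta,\Phi(v_K^*)\rangle\,dt'\Big|:\ \zeta(t')=U_K(t')\zeta(0),\ \|\zeta(0)\|_2=K^{-3/2}\Big\}.
\]

\begin{prop}\label{p:dec}
Outside an event of probability at most $e^{-E}$, the construction can be carried out so that, for every $K$, $v_K^*$ is the element that Theorem \ref{t:entropy} associates with $u$, and:
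\begin{itemize}
\item[i)] $\|\xi_K(0)-\xi_K^0\|_2\le4K^{-3/2}\mathcal N_K^{1/2}$;
\item[ii)] $\|\xi_K(t)\|_\infty\le\log K$ on $[0,T]$;
\item[iii)] $\big|\int_0^t\langle\xi_K,\Phi(v_K^*)\rangle\,dt'\big|\le\Sigma_K(t)\log K+K^{-1}$ on $[0,T]$;
\item[iv)] $\int_0^TF(\xi(t))\,dt\lessapprox\EE F(\xi^0)$ for every $F\in\mathcal F_K$.
\end{itemize}
\end{prop}

Property ii) at frequency $L$, together with $\|V_L\|_2\lesssim E^{1/2}$, gives
\begin{equation}\label{Wbounds}
\|W_L\|_\infty+L^{-1}\|\nabla W_L\|_\infty+E^{-1/2}\|\cL W_L\|_2\lesssim L^{-s}\log L .
\end{equation}
So \eqref{lo1} and \eqref{lo2} hold at every step of the induction.

\begin{proof}
Put
\[
Q(\xi)=\sum_KK^{-\delta}\sum_{F\in\mathcal F_K}\frac{F(\xi)}{\EE F(\xi^0)} .
\]
Let $Q_K((\xi_L)_{L\le K})$ be the mean of $Q$ when the $\xi_L$ with $L>K$ are replaced by $\xi_L^0$. In particular $Q_{K_0/2}=\EE Q(\xi^0)\lesssim1$.

\emph{Typical data for a fixed potential.} Fix deterministic paths $(\xi_L)_{L<K}$ that solve \eqref{linear} and satisfy ii), and fix $v_K^*\in\mathcal A(K,\Wlo,\Flo)$. Let $\mathcal G$ be the set of $g\in\Pi_KL^2$ for which $\xi_K(t)=K^{-3/2}U_K(t)g$ satisfies ii), iii) and
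\begin{equation}\label{markov}
\int_0^TQ_K(\xi(t))\,dt\le\Big(1+\frac1K\Big)\int_0^TQ_{K/2}(\xi(t))\,dt .
\end{equation}
Let $g$ be standard Gaussian. By unitarity, $\xi_K(t)$ has the law of $\xi_K^0$ at each time. The expectation of the left side of \eqref{markov} is therefore the integral on the right. By Markov's inequality, \eqref{markov} has probability at least $1/(K+1)$.

Next, $\xi_K(t,x)$ is Gaussian with bounded variance, and the integral in iii) is Gaussian with standard deviation $\Sigma_K(t)$. When $\|\xi_K(0)\|_2\le K$, these quantities and $\Sigma_K$ are Lipschitz in $(t,x)$ with constant $K^C$. A union bound over a grid shows that ii) or iii) fails with probability at most $K^Ce^{-c\log^2K}$. Hence $\PP(g\in\mathcal G)\ge1/(4K)$, and \eqref{conc} gives
\begin{equation}\label{far}
\PP\big(\operatorname{dist}(\gamma_K,\mathcal G)\ge4\mathcal N_K^{1/2}\big)\le4Ke^{-4\mathcal N_K}.
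\end{equation}

\emph{The union bound.} In each set $\mathcal G$ fix a dense sequence. Once $v_K^*$ has been chosen, define $K^{3/2}\xi_K(0)$ as the first term of this sequence whose distance to $\gamma_K$ is less than $4\mathcal N_K^{1/2}$. If there is no such term, we say that the construction fails at $K$. With this rule only countably many paths and sets occur, so all events below are measurable.

Condition on $(\gamma_L)_{L<K}$. The set $\mathcal G$ at step $K$ is then determined by the successive choices of $v_L^*$, $L\le K$. The number of sequences of choices is at most $\prod_{L\le K}e^{\mathcal N_L}\le e^{2\mathcal N_K}$. Since $\gamma_K$ is independent of the conditioning, \eqref{far} shows that the probability that \emph{some} sequence of choices fails at some step is at most
\[
\sum_K4Ke^{-2\mathcal N_K}\le e^{-E}.
\]
Outside this event every sequence of choices succeeds. In particular we may choose each $v_K^*$ according to Theorem \ref{t:entropy}, although this choice depends on $u$ and thus on all the $\gamma_L$. Properties i), ii) and iii) hold by construction. Chaining the inequalities \eqref{markov} gives $\int_0^TQ(\xi(t))\,dt\lesssim T$, which implies iv).
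\end{proof}

\subsection{The energy increment}

We work on the event of Proposition \ref{p:dec}. Put
\[
W=\sum_{K_0\le K\le2N}W_K,\qquad v=u-W,\qquad\mathcal E(t)=\tfrac12\|\nabla v(t)\|_2^2+\tfrac14\|u(t)\|_4^4 .
\]
These functions are smooth in $x$ and Lipschitz in $t$. From $\cL u=G(u)$ and $\cL W=\sum m_K(V_K\xi_K)$ we get, for almost every $t$,
\begin{equation}\label{dE}
\mathcal E'=\Im\langle HW,G(u)\rangle-\Im\langle\cL W,Hv\rangle=\sum_K\Im\langle\xi_K,\ell_KG(u)-V_K\ell_Kv\rangle .
\end{equation}

\begin{prop}\label{p:incr}
Assume that $\mathcal E\le E$ on $[0,T']$, where $0<T'\le T$. Then, for every $K$ and every $t\le T'$,
\[
\Big|\int_0^t\Im\langle\xi_K,\ell_KG(u)-V_K\ell_Kv\rangle\,dt'\Big|\lessapprox EK^{-1/2400}.
\]
\end{prop}

\begin{proof}
We drop the index $K$ from $V$, $v^*$ and $\Sigma$, and we write $u=z+w$ with $z=v+\Wlo$. The path $v$ satisfies \eqref{A1} on $[0,T']$. By \eqref{Wbounds}, it satisfies \eqref{A2} with $\rho=G(z+w)-G(z)-\cL w$, and it is compatible with $u$. Theorem \ref{t:entropy} and Propositions \ref{p:lip} and \ref{p:nf} therefore give
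\begin{equation}\label{close}
\int_0^{T'}\big(\|\Phi(v)-\Phi(v^*)\|_1+\|\mathcal R\|_1\big)dt\lessapprox K^{1/2}E^{3/4}\varepsilon_K+E/K\lesssim EK^{-1/48}.
\end{equation}

We use \eqref{nf} and expand $\Im\langle\eta,G(z+w)-G(z)\rangle$. The integrand in the statement becomes $D_1+D_2+D_3$, where
\begin{align*}
D_1&=\Im\langle\xi_K,\Phi(v)+\mathcal R-\tfrac12(\cL-V\Pi)\Gamma(v)\rangle,\\
D_2&=\beta^w(\Wlo,\Wlo)+\Im\int_M\big(2\bar z\eta|w|^2+z\eta\bar w^2+\eta\bar w|w|^2\big),\\
D_3&=\Im\langle\xi_K,\Psi(v)\rangle+\beta^w(v,v)+2\beta^w(\Wlo,v).
\end{align*}
By property iv), the bounds of Propositions \ref{p:space} and \ref{p:time} hold along $\xi(t)$, with $\int_0^T\!dt$ in place of $\EE$.

\medskip\noindent\textbf{Estimate of $D_1$.}
For every solution $\zeta$ of \eqref{linear} in $\Pi L^2$ and every function $f(t,x)$ that is Lipschitz in $t$ and smooth in $x$,
\begin{equation}\label{ibp}
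\langle\zeta,(\cL-V\Pi)f\rangle=-i\frac d{dt}\langle\zeta,f\rangle .
\end{equation}
Since $(\cL-V\Pi)\ell v=\ell G(z)+\ell\rho-V\ell v$, the identity \eqref{nf} can be written
\[
\Phi(v)=(\cL-V\Pi)\big(\ell v+\tfrac12\Gamma(v)\big)-\ell\rho-\Psi(v)-\mathcal R .
\]
Take $\|\zeta\|_2=K^{-3/2}$, so that $\|\zeta\|_\infty\lesssim1$. By \eqref{sizes} and \eqref{A2}, the functions $\ell v$, $\Gamma(v)$, $\ell\rho$ and $\Psi(v)$ have $L^2$ norm $\lessapprox KE^{1/2}$. With \eqref{ibp} and \eqref{close}, we find
\[
\Sigma(t)\lessapprox K^{-1/2}E^{1/2}+EK^{-1/48}\lesssim EK^{-1/48}\qquad(t\le T').
\]
Property iii) now bounds $\int_0^t\langle\xi_K,\Phi(v^*)\rangle$. Property ii) and \eqref{close} bound the contributions of $\Phi(v)-\Phi(v^*)$ and $\mathcal R$. By \eqref{ibp} and \eqref{sizes}, the term with $\Gamma$ contributes $\lessapprox K^{-1/2}E$. Thus $|\int_0^tD_1|\lessapprox EK^{-1/48}$.

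\medskip\noindent\textbf{Estimate of $D_2$.}
Write $z=v+\Wlo$. The terms without $v$ have the form $\int Z$, and $|\int Z|\le K^{-1/2}\|Z\|_*$. The others have the form $\int Zv^\pm$ with $Z$ as in Proposition \ref{p:space} ii). By \eqref{dual}, $\int_0^t|D_2|\lessapprox K^{-1/2}E^{1/2}$.

\medskip\noindent\textbf{Estimate of $D_3$.}
We prove the two bounds
\begin{equation}\label{two}
\Big|\int_0^tD_3\Big|\lessapprox E^{3/4},\qquad\Big|\int_0^tD_3\Big|\lessapprox E^2K^{-1/480}.
\end{equation}
Their geometric mean with weights $\frac45$ and $\frac15$ is $EK^{-1/2400}$, so they complete the proof.

By \eqref{T}, $\|\Psi(v)\|_1\lessapprox K^{3/2}\|z\|_2|\Wlo|_\infty|v|_2\lessapprox E^{3/4}$. The two terms with $\beta^w$ are bounded by \eqref{dual} and Proposition \ref{p:space} i). This gives the first bound.

For the second, write $f^\flat=P_{\le R}f$ and $v^\sharp=v-v^\flat$. We have
\[
\|z-z^\flat\|_2\lessapprox R^{-1/2}E^{1/2},\qquad|\Wlo-W'|_\infty\lessapprox(KR)^{-1/2},\qquad\|v^\sharp\|_4\lesssim R^{-1/4}E^{1/2}.
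\]
By \eqref{T}, we may replace $\Im\langle\xi_K,\Psi(v)\rangle$ by $\alpha(z^\flat,v)$ at a cost $\lessapprox R^{-1/2}E$. Moreover,
\begin{align*}
\beta^w(v,v)+2\beta^w(\Wlo,v)={}&\beta^{w''}(v+2\Wlo,v)+\beta^{w'}(v^\sharp,v^\sharp)+2\beta^{w'}(W^\sharp,v)\\
&+\beta^{w'}(v^\flat,2v-v^\flat)+2\beta^{w'}((\Wlo)^\flat,v).
\end{align*}
By \eqref{dual} and Proposition \ref{p:space} i), the three terms on the first line contribute $\lessapprox R^{-1/4}E=EK^{-1/480}$.

We are left with three terms $\alpha(\phi,q)$ or $\beta^{w'}(\phi,q)$. In each of them $\phi$ has frequencies at most $2R$, and
\[
\|\phi\|_2+\|q\|_2\lesssim E^{1/4},\qquad\|q\|_{H^1}\lesssim E^{1/2},\qquad\|\cL\phi\|_2+\|\cL q\|_2\lesssim E^{3/2}.
\]
Expand $\phi$ in the real basis $(e_j,ie_j)$. The term becomes a sum, over $Y\in\mathfrak Y$, of functions
\[
f_Y(t)=c_Y(t)\Re\langle Y(\xi(t)),q(t)\rangle,\qquad|c_Y|\lesssim E^{1/4},\quad|c_Y'|\lesssim R^2E^{3/2}.
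\]
By \eqref{elem} and ii), $\|Y(\xi(t))\|_2\lessapprox KR^2$.

Let $0\le h\le\tau=K^{-3/2}$ and $t'+h\le t$. Duhamel's formula gives, for $L\le KR$,
\[
\|q(t'+h)-e^{-ihH}q(t')\|_2\lesssim\tau E^{3/2},\qquad\|\xi_L(t'+h)-e^{-ihH}\xi_L(t')\|_2\lessapprox\tau E^{1/2}.
\]
By Bernstein's inequality and ii), it follows that $\|e^{-ihH}\xi_L(t')\|_\infty\lessapprox R^{3/2}E^{1/2}$. Hence
\[
\|Y(\xi(t'+h))-Y(e^{-ihH}\xi(t'))\|_2\lessapprox KR^{7/2}\tau E .
\]
Replacing first $c_Y$, then $q$, then $\xi$, we obtain
\[
\Big|f_Y(t'+h)-c_Y(t')\Re\langle e^{ihH}Y(e^{-ihH}\xi(t')),q(t')\rangle\Big|\lessapprox KR^4\tau E^2 .
\]
Up to an error $O(\tau\sup|f_Y|)$, the integral $\int_0^tf_Y$ equals $\int_0^{(t-\tau)_+}\tau^{-1}\int_0^\tau f_Y(t'+h)\,dh\,dt'$. Therefore, by Proposition \ref{p:time} and iv),
\[
\sum_Y\Big|\int_0^tf_Y\Big|\lessapprox R^7K^{-1/2}E^2+E^{3/4}\int_0^T\sum_Y\|\widetilde Y(\xi(t'))\|_{H^{-1}}dt'\lessapprox R^7K^{-1/16}E^2 .
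\]
As $R^7K^{-1/16}=K^{-1/240}$, this proves \eqref{two}.
\end{proof}

\subsection{Proof of Theorem \ref{t:apriori}}

By Fernique's theorem, $\sum_KK^{-\delta}\|\xi_K^0\|_4\le E^\delta$ outside an event of probability $\lesssim\exp(-cE^{2\delta})$. Assume this, and assume the conclusions of Proposition \ref{p:dec}. Then $\|u(0)\|_4\lesssim E^\delta$ and
\[
v(0)=P_{\le N}v_0+\sum_{K<K_0}m_K\xi_K^0+\sum_{K_0\le K\le2N}m_K(\xi_K^0-\xi_K(0)).
\]
By property i),
\[
\|\nabla v(0)\|_2\lesssim1+K_0^{1/2+2\delta}E^\delta+\sum_{K\ge K_0}K^{-1+\delta}\mathcal N_K^{1/2}\lesssim E^{1/2-\delta}+E^{1/2}K_0^{\delta-1/40}.
\]
So $\mathcal E(0)\le E/4$ for large $E$. As long as $\mathcal E\le E$, the identity \eqref{dE} and Proposition \ref{p:incr} give
\[
|\mathcal E(t)-\mathcal E(0)|\lesssim E\sum_{K\ge K_0}K^{C\delta-1/2400},
\]
which is at most $E/4$ when $\delta$ is small and $E$ is large. By continuity, $\mathcal E\le E$ on all of $[0,T]$.

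It follows that $\|v\|_{H^1}\lesssim E^{1/2}$ and $\|\cL v\|_2\lesssim E^{3/2}$. By \eqref{Wbounds}, $W$ is bounded in $L^\infty\cap H^\sigma$. For $p\ge6$, the Bernstein and Cauchy--Schwarz inequalities give
\[
\|v\|_p\lesssim\sum_LL^{1/2-3/p}\|P_Lv\|_6\lesssim p^{1/2}\Big(\sum_LL\|P_Lv\|_6^2\Big)^{1/2}.
\]
By \eqref{strich}, the norms in the theorem are $\lesssim T^{1/2}E^{3/2}$, which is less than $E^2$ for large $E$. \hfill$\boxtimes$

\section{Proofs of the theorems}\label{s:proofs}

\subsection{Uniqueness and stability}

We use the argument of Yudovich, as in \cite{BGT04}. In this subsection $T>0$ is arbitrary.

\begin{prop}\label{p:stab}
Let $u,u'\in\mathcal Y_T$ be solutions of \eqref{NLS} with norms at most $B$. There is $C$, depending only on $M$, such that with $D=CB^2$,
\[
\sup_{|t|\le T}\frac{\|u(t)-u'(t)\|_2^2}{D}\le\Big(\frac{\|u(0)-u'(0)\|_2^2}{D}\Big)^{\exp(-CB^2)} .
\]
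\end{prop}

\begin{proof}
Put $y=\|u-u'\|_2^2$ and $\mu(t)=\sup_{p\ge6}p^{-1/2}(\|u\|_p+\|u'\|_p)$. Take $C$ so large that $D\ge e^3y$ and $D\ge\|u-u'\|_6^2$. Since $\cL(u-u')\in L^\infty L^2$, the function $y$ is Lipschitz. For $p\ge3$, H\"older's inequality and interpolation between $L^2$ and $L^6$ give
\[
|y'|\lesssim(\|u\|_{2p}+\|u'\|_{2p})^2\,\|u-u'\|^2_{2p/(p-1)}\lesssim p\,\mu^2\,y\,(D/y)^{3/(2p)} .
\]
Where $y>0$ we choose $p=\log(D/y)$, and we obtain $|(\log\log(D/y))'|\lesssim\mu^2$. As $\mu\in L^2$, either $y$ vanishes identically or it never vanishes. The result follows by integration.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

Part i) of Theorem \ref{thm1} was proved in Section \ref{s:data}, and uniqueness follows from Proposition \ref{p:stab}.

Fix $T$ and $\sigma<s$. By Theorem \ref{t:apriori}, the sequence $(u_N)$ is bounded in probability in $\mathcal Y_T$ and in $L^\infty([-T,T];H^{\sigma'})$ for every $\sigma'<s$. The data $P_{\le N}u_0^\omega$ converge almost surely in $L^2$. By Proposition \ref{p:stab}, $(u_N)$ is a Cauchy sequence in probability in $C([-T,T];L^2)$. By interpolation it is also one in $C([-T,T];H^\sigma)$.

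Let $u$ be the limit. Along a subsequence the convergence is almost sure for all $T$ and $\sigma<s$. The norms in Theorem \ref{t:apriori} are lower semicontinuous for convergence in $C([-T,T];L^2)$, so $u$ satisfies the same tail bound. We apply the Borel--Cantelli lemma with $E=2^j$. Almost surely, $u\in\mathcal Y_T$ for every $T$, and $\|u(t)\|_{H^\sigma}\le C_{\omega,\sigma}(1+|t|)^{2/\delta}$.

Finally, interpolation with the $L^6$ bound shows that $u_N\to u$ in probability in $L^\infty([-T,T];L^3)$. Thus $G(u_N)\to G(u)$ in probability in $L^\infty([-T,T];L^1)$, and $u$ solves \eqref{NLS} with data $u_0^\omega$. \hfill$\boxtimes$

\section{Scope of the result}

The only dispersive information that we have used is Proposition \ref{p:BGT}, on times of order $1/L$ at frequency $L$. This is why no assumption on the geodesic flow is needed, and why $\delta$ does not depend on $M$.

The theorem covers the whole subcritical range, the critical exponent, and a short supercritical interval. We have not optimized $\delta$, and the proof gives a very small value. It does not reach every $s>0$, as the positive probability result of \cite{Po} does on $\R^3$. The covariance in \eqref{data} is also a smooth function of the Laplacian, whereas \cite{BT08,Po} randomize arbitrary coefficients. We used this in Section \ref{s:data}, to obtain white noises whose law is preserved by every unitary flow.

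\end{document}
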